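\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[english]{babel}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Pp}{\mathbf P}
\newcommand{\Ep}{\mathbf E}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\Pa}{\mathcal P}
\newcommand{\E}{\mathcal E}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\diam}{diam}

\title{On the coarsening of Brownian droplets coalescing\\ at a fixed volume fraction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

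\begin{abstract}
In this paper we study an infinite system of \textit{coalescing Brownian droplets} (\textit{CBD model}). The droplets are balls which start from a Poisson distribution, diffuse with a coefficient depending on their size, and merge on contact, conserving mass and centre of mass. We prove that at a fixed small volume fraction $\phi$ they coarsen at the rate predicted by mean field theory, for all times. For Stokes--Einstein diffusion in three dimensions, the mean radius is of order $(1+\phi t)^{1/3}$ and the number density is of order $\phi/(1+\phi t)$, with constants independent of $\phi$ and $t$. This is the Binder--Stauffer law. We obtain the corresponding law in every dimension $d\geq 2$ for diffusivities $m^{-\alpha}$, where $m$ is the mass and $\alpha>-2/d$, including the logarithmic corrections in the plane. Moreover, we prove that in this range the infinite system is globally well posed with probability one. For volume conserving droplets, no global stationary and adapted solution exists if $\alpha<-2/d$.
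\end{abstract}

\tableofcontents

\section{Introduction}

This paper deals with infinitely many spherical droplets which diffuse in $\R^d$, $d\geq2$. Two droplets which touch are replaced at once by a single ball, placed at their centre of mass and carrying the sum of their masses. We determine how fast the droplets grow when the initial density is small but fixed.

\bigskip

The problem comes from the theory of emulsions and of phase separation in liquid mixtures. In three dimensions, Smoluchowski \cite{Sm} described the densities $f_m$ of droplets of mass $m$ by the equation
\begin{equation}\label{eq:smol}
\partial_t f_m=\frac12\sum_{k<m}K(k,m-k)f_kf_{m-k}-f_m\sum_{k\geq1}K(k,m)f_k .
\end{equation}
Here $K(m,k)$ is a constant multiple of $(D(m)+D(k))(r(m)+r(k))$, where $r(m)=m^{1/3}$ is the radius and $D(m)$ is the diffusivity. Under the Stokes--Einstein relation $D=1/r$ the kernel is homogeneous of degree zero. The number density $n(t)$ and the typical radius $R(t)$ should therefore behave as
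\begin{equation}\label{eq:BS}
n(t)\asymp\frac{\phi}{1+\phi t},\qquad R(t)\asymp(1+\phi t)^{1/3},
\end{equation}
where $\phi$ is the volume fraction. As a mechanism of coarsening, \eqref{eq:BS} is associated with Binder and Stauffer \cite{BS} and Siggia \cite{Si}. Scaling arguments and simulations for other diffusivities and dimensions can be found in \cite{KR,Me}.

Equation \eqref{eq:smol} neglects correlations, which is natural if $\phi\to0$ while the number of collisions per particle stays bounded. The law \eqref{eq:BS} concerns a different regime, namely $t\to\infty$ with $\phi$ fixed. The ratio between the radius of the droplets and their distance then does not tend to zero, and correlations have an unlimited time to build up. Moreover, a newly formed droplet may overlap a third one, so that mergers occur in instantaneous cascades. It is not clear a priori that the infinite system can be defined at all.

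\bigskip

Our main result is that the infinite system is well defined and satisfies \eqref{eq:BS} for all $t\geq0$ and all $\phi\leq\phi_0$, with universal constants. More generally, we consider
\begin{equation}\label{eq:rD}
r(m)=m^{\chi},\quad 0<\chi\leq\frac1d,\qquad D(m)=m^{-\alpha},\qquad \beta:=1+\alpha-(d-2)\chi .
\end{equation}
The choice $\chi=1/d$ means conservation of volume, while $d=2$, $\chi=1/3$ describes three-dimensional drops on a planar substrate. Let $\rho$ be the initial number density. For $\alpha>-2/d$ we prove that the typical mass at large times is of order $(\rho t)^{1/\beta}$ if $d\geq3$, and of the same order with an explicit logarithmic correction if $d=2$.

The key idea is taken from Nota and Vel\'azquez \cite{NV}, who studied a single particle moving at constant speed and absorbing fixed Poisson obstacles. They observed that, because of the centre of mass rule, the jumps of the particle are controlled by the growth of its size. They used this to exclude blow up at small positive volume fraction. The observation is deterministic, and we apply it to every droplet of the many-body system. It shows that the path of each initial particle is a time changed Brownian motion plus an error which is bounded by a multiple of the current radius, however complicated the correlations are.

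This is used three times. First, a droplet whose mass changes little is almost undisturbed, so that two nearby droplets must grow or meet with the expected probability. This gives the lower bound for the growth. Second, two particles can belong to a droplet of radius $R$ only if a Brownian motion started from their relative position has entered a ball of radius $CR$. The clock of this Brownian motion is controlled by the lower bound, and a count of pairs gives the matching upper bound. Third, the constituents of a large droplet must come from a ball of comparable size. At low density this is very unlikely, and the infinite dynamics can be constructed.

\bigskip

As far as we know, the growth law at fixed density has not been proved before, in any dimension $d\geq2$, for diffusing particles whose size and mobility depend on their mass. The derivations of coagulation equations from Brownian particles in \cite{LN,HR1,HR2,YRH} concern a vanishing interaction range and bounded intervals of the kinetic time. At fixed density, the decay of the number density is known for coalescing random walks \cite{BG} and for variants with random coalescence \cite{BK}, where the particles neither grow nor slow down. For several deterministic models of coarsening, the method of Kohn and Otto \cite{KO} gives time averaged bounds on the growth from above only.

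The closest results concern the cluster-cluster model on $\Z^d$, in which rigid clusters of mass $m$ move at rate $m^{-\alpha}$. For $d=1$, Berger, Procaccia and Sharon \cite{BPS} identified the growth exponent $1/(\alpha+2)$ for $\alpha>-2$ and proved blow up for $\alpha<-2$. Berger, Procaccia, Schmid and Sharon \cite{BPSS} study construction and blow up in higher dimensions. They list the growth rate among the open problems and discuss heuristically variants in which the clusters remain ball-like. The CBD model is a continuum variant of this kind: if $\chi=1/d$ and $D=r^{-a}$ with $a>-2$, we find that the radius grows like $t^{1/(a+2)}$. We make no claim about rigid clusters.

Two further ingredients are borrowed. Pairing particles which lie in a common box is a classical device for coalescing random walks, see \cite{BG}. The construction of the dynamics follows the idea of Harris \cite{Ha} of cutting time into intervals in which the interactions do not percolate, and the absence of percolation is proved with the recursion of Gou\'er\'e \cite{Go}.

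\bigskip

The paper is organized as follows. Section \ref{sec:model} contains the definition of the model, the estimate for the jumps and the statements of the results. The growth law is proved in Section \ref{sec:growth}. Section \ref{sec:further} treats the number density and the case $\beta<0$. In Section \ref{sec:WP}, which does not depend on Sections \ref{sec:growth} and \ref{sec:further}, we prove global well posedness. Some standard hitting estimates are recalled in the Appendix.

\section{The particle model and main results}\label{sec:model}

\subsection{The CBD model}

We fix $d\geq2$, $\chi\in(0,1/d]$ and $\alpha\in\R$, and use the notation \eqref{eq:rD}. Unless otherwise stated, positive constants $c,C$ depend only on $d,\chi,\alpha$. We write $f\asymp g$ if $cg\leq f\leq Cg$, and $\B(x,R)$ for the closed ball of centre $x$ and radius $R$.

Let $\omega=\{x_i\}$ be a Poisson process in $\R^d$ with intensity $\rho\leq 1/e$. Its points are called \textit{monomers}, and we identify $i$ with $x_i$. Each monomer is marked with an independent standard Brownian motion $B_i$ in $\R^d$. We denote by $(\F_t)$ the usual augmentation of the filtration generated by $\omega$ and these motions. Monomers are ordered by the lexicographic order of their initial positions, which is invariant under translations.

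A \textit{droplet} is a finite set $A$ of monomers, together with a centre $X_A$ and a \textit{leader} $\ell(A)\in A$. Its mass is $|A|$. Two droplets \textit{touch} if $|X_A-X_{A'}|\leq r(|A|)+r(|A'|)$. For a finite set $S\subset\omega$ we start from the droplets $\{i\}$, $i\in S$, with centres $x_i$, and apply the following rules.
\begin{itemize}
\item[1)] If some pairs of droplets touch, we take the pair $A,A'$ whose sorted pair of leaders comes first in lexicographic order. We replace it by $A\cup A'$, with centre
\begin{equation}\label{eq:merge}
X_{A\cup A'}=\frac{|A|X_A+|A'|X_{A'}}{|A|+|A'|}.
\end{equation}
The new leader is that of the heavier droplet, or the first of the two leaders if the masses are equal. This step is a \textit{merger}. It takes no time, and is repeated until no pair touches.
\item[2)] As long as no pair touches, the droplets move according to $dX_A=\sqrt{D(|A|)}\,dB_{\ell(A)}$.
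\end{itemize}
There are at most $|S|-1$ mergers, so these rules define an evolution for all times and all continuous paths $B_i$. We call it the \textit{system} $S$. We denote by $\Pa^S_t$ the partition of $S$ into droplets at time $t$, after all the mergers occurring at that time. The leaders only serve to order simultaneous mergers and to define all the systems on one probability space.

The rules have the following \textit{consistency property}. Let $S'\subset S$. As long as no merger of the system $S$ has joined a monomer of $S'$ to a monomer of $S\setminus S'$, the droplets contained in $S'$ perform the same motions and mergers as in the system $S'$. This follows by induction on the mergers, because a touching pair in $S'$ which comes first in $S$ also comes first in $S'$.

\begin{definition}\label{def:sol}
A solution of the CBD model is a family $(\Pa_t)_{t\geq0}$ of partitions of $\omega$ into finite sets with the following property. If $S$ is a finite union of blocks of $\Pa_t$ and $s\leq t$, then $S$ is a union of blocks of $\Pa_s$, and these blocks form $\Pa^S_s$.

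A solution, defined with probability one, is regular if it is a measurable function of the marked configuration which commutes with translations, and if $\Pa_t$ is $\F_t$-measurable for every $t$.
\end{definition}

By consistency, the history of a block $A$ of $\Pa_t$, including centres and leaders, is that of the system $A$. Taking for $S$ the union of two blocks, we see that distinct droplets of a solution do not touch.

We shall count monomers, droplets, mergers and pairs of these. Such a family of objects, each with a location in $\R^d$, is \textit{covariant} if it is a function of the marked configuration which commutes with the translations of a lattice $h\Z^d$. Its \textit{density} is the expected number of objects in a lattice cell, divided by $h^d$. We use the mass transport principle in the following form. If each object $y$ of one family sends a covariant amount $F(y,z)\geq0$ to each object $z$ of another family, then the expected amounts sent and received per unit volume are equal. Indeed, the expected amount sent from one cell to another depends only on the difference of the two cells. In particular, densities do not depend on how the objects are located.

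For a regular solution, $\Pp$ and $\Ep$ denote the Palm probability and expectation. Thus $\rho\,\Pp(E)$ is the density of the monomers with the property $E$. We write $m(t)$ for the mass of the droplet containing the typical monomer, and $n(t)$ for the density of droplets. By mass transport,
\begin{equation}\label{eq:n}
n(t)=\rho\,\Ep[1/m(t)] .
\end{equation}

\subsection{Kinematics of mergers}

In a finite system or in a solution, let $m_i(t)$ and $X_i(t)$ be the mass and the centre of the droplet containing $i$. We write
\begin{equation}\label{eq:dec}
X_i(t)=x_i+Y_i(t)+J_i(t).
\end{equation}
Here $Y_i(t)$ is the total displacement due to rule 2), and $J_i(t)$ is the sum of the jumps due to rule 1) in the time interval $[0,t]$. The next lemma is the displacement estimate of \cite[Appendix A]{NV}, written for general $d$ and $\chi$.

\begin{lemma}\label{lem:jump}
For every monomer $i$ and all $0\leq s\leq t$,
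\[
|J_i(t)-J_i(s)|\leq\frac2\chi\big(r(m_i(t))-r(m_i(s))\big),\qquad |J_i(t)|\leq\frac2\chi\, r(m_i(t)).
\]
\end{lemma}

\begin{proof}
Suppose that a droplet of mass $m$ merges with one of mass $m'$. Their centres are at distance at most $2r(m+m')$. By \eqref{eq:merge} and the concavity of $r$, the first centre jumps by at most
\[
2m'(m+m')^{\chi-1}\leq\frac2\chi\big(r(m+m')-r(m)\big).
\]
These bounds telescope along the successive droplets containing $i$.
\end{proof}

Let $\sigma_{ij}$ be the first time at which $i$ and $j$ belong to the same droplet.

\begin{lemma}\label{lem:DDS}
Consider a regular solution, two monomers $i\neq j$ and $t\geq0$. On an extension of the probability space there is a standard Brownian motion $W$ in $\R^d$, independent of $\F_t$, such that for all finite $u$ with $t\leq u\leq\sigma_{ij}$,
\[
(Y_i-Y_j)(u)-(Y_i-Y_j)(t)=W(\Xi(u)),\qquad \Xi(u)=\int_t^u\big(D(m_i(s))+D(m_j(s))\big)\,ds .
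\]
\end{lemma}

\begin{proof}
The masses and the leaders are adapted and piecewise constant, so $Y_i$ and $Y_j$ are continuous local martingales. Before $\sigma_{ij}$ the two leaders are different. The left hand side, stopped at $\sigma_{ij}\vee t$, therefore has brackets $\delta_{kl}\,\Xi$. By the Dambis--Dubins--Schwarz theorem, a continuous local martingale which starts at zero and has such brackets equals $W\circ\Xi$, where $W$ is a Brownian motion independent of the initial $\sigma$-algebra. See \cite[Theorem 18.4]{Ka}.
\end{proof}

\subsection{Main results}

Mean field theory suggests that droplets of mass $m$ survive for a time of order
\begin{equation}\label{eq:T}
T(m):=\frac{\Gamma(m)\,m^{\beta}}{\rho},\qquad
\Gamma(m):=\begin{cases}1,& d\geq3,\\ \log\big(m^{1-2\chi}/\rho\big),& d=2,\end{cases}
\end{equation}
for $m\geq1$. Since $\Gamma\geq1$ is nondecreasing,
\begin{equation}\label{eq:Tratio}
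T(m)\leq (m/m')^{\beta}\,T(m')\qquad\text{for }1\leq m\leq m'.
\end{equation}
If $\beta>0$ we define $M(t)=1$ for $t\leq T(1)$, and $M(t)$ by $T(M(t))=t$ otherwise. Thus $M(t)\asymp(1+\rho t)^{1/\beta}$ if $d\geq3$. If $d=2$ and $\chi=1/2$, then $M(t)\asymp(1+\rho t/|\log\rho|)^{1/\beta}$. If $d=2$ and $\chi<1/2$, then $M(t)$ is of order $(\rho t/\log t)^{1/\beta}$ as $t\to\infty$.

\begin{theorem}\label{th:growth}
Let $\beta>0$. There exist $\rho_0,\kappa,C>0$, depending only on $d,\chi,\alpha$, such that for $\rho\leq\rho_0$ every regular solution satisfies
\begin{equation}\label{eq:main}
\Pp\Big(\frac{M(t)}{\lambda}\leq m(t)\leq\lambda M(t)\Big)\geq1-C\lambda^{-\kappa}\qquad\text{for all }t\geq0,\ \lambda\geq1 .
\end{equation}
Moreover, the following estimates hold for all $t\geq0$.
\begin{itemize}
\item[i)] If $\alpha\geq0$, then $\Ep[r(m(t))]\asymp r(M(t))$.
\item[ii)] If $\beta>1$, or if $\beta=1$ and $d\geq3$, then $n(t)\asymp\rho/M(t)$.
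\end{itemize}
\end{theorem}

Our second result provides the solution to which Theorem \ref{th:growth} applies. Notice that $\beta\geq\alpha+2/d$, with equality if $\chi=1/d$ or $d=2$.

\begin{theorem}\label{th:WP}
Let $\alpha>-2/d$. There exists $\rho_0=\rho_0(d,\chi,\alpha)>0$ such that, for $\rho\leq\rho_0$, the CBD model has exactly one solution with probability one, and this solution is regular. For every monomer $i$ and every $t$, the history of the droplet of $i$ up to time $t$ is the same as in the system $S$, for all sufficiently large finite sets $S\subset\omega$.
\end{theorem}

The third result shows that the range of $\alpha$ is optimal when $\chi=1/d$ or $d=2$, except possibly for the endpoint.

\begin{theorem}\label{th:gel}
If $\beta<0$, there is no regular solution for any $\rho\in(0,1/e]$.
\end{theorem}

\begin{remark}
For $d=3$ and $\chi=\alpha=1/3$ we have $\beta=1$ and $\phi=4\pi\rho/3$. Theorems \ref{th:growth} and \ref{th:WP} then give \eqref{eq:BS} with $R(t)=\Ep[r(m(t))]$. In general, \eqref{eq:main} with $t=2^k$ and $\lambda=k^{2/\kappa}$, the Borel--Cantelli Lemma and monotonicity show that $\log m_i(t)/\log t\to1/\beta$ for every $i$, with probability one.
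\end{remark}

\begin{remark}
Our estimates identify orders of magnitude. We do not prove that the law of $m(t)/M(t)$ converges, and we do not determine the optimal $\rho_0$. Some restriction on $\rho$ is necessary if $\chi=1/d$, because the volume fraction is conserved and disjoint balls cannot fill more than the whole space.
\end{remark}

\section{Proof of the growth law (Theorem \ref{th:growth})}\label{sec:growth}

In this section and in the next one we consider a regular solution. We fix $b\in(0,1]$, with $b<1$ if $d=2$, and allow constants to depend on $b$. The growth law will follow from two propositions.

\begin{proposition}\label{prop:low}
Let $\beta>0$. For all $m\geq1$ and $t>0$ we have $\Pp(m(t)\leq m)\leq C\,(T(m)/t)^b$.
\end{proposition}

\begin{proposition}\label{prop:up}
Let $\beta>0$. There exist $\rho_0,\kappa>0$, with $\kappa>\chi$ if $\alpha\geq0$, such that for all $\rho\leq\rho_0$, $M\geq1$ and $\lambda\geq1$,
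\[
\Pp\big(m(T(M))>\lambda M\big)\leq C\lambda^{-\kappa}.
\]
\end{proposition}

For a standard Brownian motion $W$ in $\R^d$ and $a,s>0$ we set
\[
H(z,a,s):=\PP\big(\exists\, u\leq s:\ |z+W(u)|\leq a\big),\qquad
\capa(a,s):=\begin{cases}a^{d-2},& d\geq3,\\ 1/\log(e+s/a^2),& d=2.\end{cases}
\]
The function $\capa$ is increasing in $a$ and nonincreasing in $s$. The bounds for $H$ which we need are in Lemma \ref{lem:hit}.

\subsection{Two nearby droplets must grow}

We set $q:=5/4$. Since $q^\chi-1\leq\chi(q-1)$, we have
\begin{equation}\label{eq:q}
\frac2\chi(q^\chi-1)\leq\frac12 .
\end{equation}

\begin{lemma}\label{lem:pair}
Let $h>0$ and $t\geq0$. Consider the event that $i$ and $j$ belong at time $t$ to different droplets, with $m:=m_i(t)\leq m':=m_j(t)$ and $|X_i(t)-X_j(t)|\leq\sqrt d\,h$. Let $s\geq h^2/D(m)$ be $\F_t$-measurable. On this event,
\[
\PP\big(m_i(t+s)\geq qm\ \text{ or }\ m_j(t+s)\geq qm'\ \big|\ \F_t\big)\geq c\,h^{2-d}\capa(r(m),h^2).
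\]
\end{lemma}

\begin{proof}
Suppose that $m_i(t+s)<qm$ and $m_j(t+s)<qm'$. Then $\sigma_{ij}>t+s$, since otherwise $m_i(t+s)\geq2m$. Hence $|X_i-X_j|>r(m)+r(m')$ throughout $[t,t+s]$. By Lemma \ref{lem:jump} and \eqref{eq:q}, the jumps in this interval change $X_i-X_j$ by at most $\frac12(r(m)+r(m'))$. With $z=X_i(t)-X_j(t)$ and the notation of Lemma \ref{lem:DDS}, we obtain
\[
|z+W(\Xi(u))|>\tfrac12\big(r(m)+r(m')\big)\geq r(m)\qquad\text{for }t\leq u\leq t+s .
\]
Moreover $\Xi$ is continuous and $\Xi(t+s)\geq s\,q^{-|\alpha|}D(m)\geq s_0:=q^{-|\alpha|}h^2$. Therefore $z+W$ avoids $\B(0,r(m))$ up to time $s_0$.

It follows that the probability in the statement is at least $H(z,r(m),s_0)$. The two droplets do not touch at time $t$, so $r(m)\leq|z|\leq\sqrt d\,h$. We conclude by Lemma \ref{lem:hit} ii).
\end{proof}

\subsection{Proof of Proposition \ref{prop:low}}

For $k\geq0$ let $\mu_k=q^k$ and $T_k=T(\mu_k)$. A droplet is \textit{of class $k$} if its mass lies in $[\mu_k,\mu_{k+1})$. We define
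\[
\theta_k(t):=\Pp(m(t)<\mu_{k+1}),\qquad \theta_{-1}:=0,\qquad u_k:=\theta_k-\theta_{k-1}.
\]
Each $\theta_k$ is nonincreasing in time. The next lemma bounds the time during which a class can hold a given fraction of the mass. It is valid for every $\alpha\in\R$.

\begin{lemma}\label{lem:flux}
For all $k\geq0$, $u\in(0,1]$ and $t_0\geq0$, the Lebesgue measure of $\{t\geq t_0:\ u_k(t)\geq u\}$ is at most $C\,T_k\,\theta_k(t_0)\,u^{-1-1/b}$.
\end{lemma}

\begin{proof}
We define $h$ and $s$ by
\[
h^d=\frac{2\mu_{k+1}}{\rho u},\qquad s=\frac{q^{|\alpha|}h^2}{D(\mu_k)} .
\]
Suppose that $u_k(t)\geq u$. The droplets of class $k$ at time $t$ then have density at least $\rho u/\mu_{k+1}=2h^{-d}$. In each cell of the lattice $h\Z^d$ we group the droplets of class $k$ centred in that cell into disjoint pairs, following the order of their leaders. At most one droplet per cell is left over, so the pairs have density at least $\frac12h^{-d}$.

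Lemma \ref{lem:pair} applies to every pair. With conditional probability at least $c\,h^{2-d}\capa(r(\mu_k),h^2)$, all the monomers of one of its two droplets belong at time $t+s$ to a droplet of mass at least $\mu_{k+1}$. There are at least $\mu_k$ such monomers, and different pairs involve different monomers. Therefore
\[
\rho\big(\theta_k(t)-\theta_k(t+s)\big)\geq c\,\mu_kh^{2-2d}\capa(r(\mu_k),h^2).
\]
By the choice of $h$ and $s$, this gives
\[
\theta_k(t)-\theta_k(t+s)\geq c\,u^2s\,\frac{\rho\,D(\mu_k)\capa(r(\mu_k),h^2)}{\mu_k}.
\]
If $d\geq3$ the last fraction equals $1/T_k$. If $d=2$ we have $h^2/r(\mu_k)^2=2q\,e^{\Gamma(\mu_k)}/u$, and hence
\[
\log\big(e+h^2/r(\mu_k)^2\big)\leq C\,\Gamma(\mu_k)\big(1+\log(1/u)\big)\leq C\,\Gamma(\mu_k)\,u^{1-1/b}.
\]
In both cases,
\[
\theta_k(t)-\theta_k(t+s)\geq c\,u^{1+1/b}s/T_k\qquad\text{whenever }u_k(t)\geq u .
\]
The left hand side is nonnegative for all $t$, and its integral over $[t_0,\infty)$ is at most $s\,\theta_k(t_0)$. The result follows.
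\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:low}]
We fix $t_1>0$ and set
\[
N_k:=\sup_{0<t\leq t_1}\theta_k(t)\,(t/T_k)^b<\infty,\qquad N_{-1}:=0 .
\]
We claim that $N_k\leq\max(N_{k-1},C_*)$, where $C_*$ does not depend on $k$, $t_1$ or $\rho$.

Let $\gamma=q^{-\beta b}<1$ and fix $\delta\in(\sqrt\gamma,1)$. Assume that $N_k>N_{k-1}$. We choose $t\leq t_1$ such that $\theta_k(t)\geq\delta F$, where $F:=N_k(T_k/t)^b$. For $s\in[\delta t,t]$, monotonicity and \eqref{eq:Tratio} give
\[
\delta F\leq\theta_k(s)\leq F/\delta,\qquad \theta_{k-1}(s)\leq\gamma F/\delta .
\]
Thus $u_k\geq(\delta-\gamma/\delta)F>0$ on the whole interval $[\delta t,t]$. Lemma \ref{lem:flux} with $t_0=\delta t$ yields
\[
(1-\delta)t\leq C\,T_kF^{-1/b}=C\,t\,N_k^{-1/b}.
\]
This proves the claim, and by induction $N_k\leq C_*$ for all $k$. Finally, $t_1$ is arbitrary, and for $m\in[\mu_k,\mu_{k+1})$ we have $\Pp(m(t)\leq m)\leq\theta_k(t)$ and $T_k\leq T(m)$.
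\end{proof}

\subsection{Proof of Proposition \ref{prop:up}}

We fix $M\geq1$ and put $t=T(M)$. The \textit{clock} of the monomer $i$ is $\tau_i:=\int_0^tD(m_i(s))\,ds$. Given $\Lambda\geq1$, we call $i$ \textit{fast} if
\[
\tau_i>\Lambda\,t\,\max\big(D(M),D(m_i(t))\big),
\]
and \textit{slow} otherwise. Proposition \ref{prop:low} implies that fast monomers are rare.

\begin{lemma}\label{lem:clock}
There exists $p>1$, depending only on $d,\chi,\alpha$, such that the typical monomer is fast with probability at most $C\Lambda^{-p}$.
\end{lemma}

\begin{proof}
If $\alpha\leq0$, then $D$ is nondecreasing and no monomer is fast. We take $p=2$.

Let $\alpha>0$. Since $\beta-\alpha=1-(d-2)\chi>0$, we can choose $b<1<p$ with $p\alpha<b\beta$. For $0<s\leq t$ let $\bar m=M(s/t)^{1/\beta}$. Proposition \ref{prop:low} and \eqref{eq:Tratio} give
\[
\Pp(m(s)\leq y\bar m)\leq Cy^{b\beta}\qquad\text{for }0<y\leq1 ,
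\]
where the probability is zero if $y\bar m<1$. Hence $\Ep[(\bar m/m(s))^{p\alpha}]\leq C$, that is,
\[
\|D(m(s))\|_{L^p(\Pp)}\leq C\,D(M)\,(t/s)^{\alpha/\beta}.
\]
Since $\alpha<\beta$, Minkowski's inequality shows that the clock of the typical monomer has $L^p$ norm at most $C\,tD(M)$. We conclude by Markov's inequality.
\end{proof}

We next count the slow pairs which start far apart and end in the same droplet. We set
\[
\beta_0:=\min\big(\beta,\,1-(d-2)\chi\big)\in(0,1].
\]

\begin{lemma}\label{lem:pairs}
Let $y\geq1$, $m=yM$ and $a=\frac4\chi r(2m)$. Consider the ordered pairs $(i,j)$ of slow monomers with $|x_i-x_j|>2a$ which belong at time $t$ to a common droplet of mass in $(m,2m]$. Their density is at most
\[
C\rho\,m\,\Lambda\,y^{-\beta_0}(1+\log y).
\]
\end{lemma}

\begin{proof}
For such a pair we have $\sigma_{ij}\leq t$ and $X_i(\sigma_{ij})=X_j(\sigma_{ij})$. We apply Lemma \ref{lem:DDS} from time zero. By \eqref{eq:dec} and Lemma \ref{lem:jump},
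\[
|x_i-x_j+W(\Xi(\sigma_{ij}))|=|J_i(\sigma_{ij})-J_j(\sigma_{ij})|\leq a .
\]
Since both monomers are slow and $D$ is monotone,
\[
\Xi(\sigma_{ij})\leq\tau_i+\tau_j\leq s:=2\Lambda\,t\,\max(D(M),D(2m)).
\]
The number $s$ is deterministic and $W$ is independent of $\F_0$. Conditionally on $\F_0$, a given pair is therefore counted with probability at most $H(x_i-x_j,a,s)$. The second factorial moment density of $\omega$ is $\rho^2$. By Lemma \ref{lem:hit} i), the density to be estimated is at most
\[
\rho^2\int_{|z|>2a}H(z,a,s)\,dz\leq C\rho^2s\capa(a,s).
\]

Recall that $\rho\,tD(M)=\Gamma(M)M^{1-(d-2)\chi}$. Consequently
\[
\frac{\rho\,s\,m^{(d-2)\chi}}{m}\leq C\Lambda\,\Gamma(M)\,y^{(d-2)\chi-1}\max(1,y^{-\alpha})=C\Lambda\,\Gamma(M)\,y^{-\beta_0}.
\]
If $d\geq3$ this finishes the proof, because $\Gamma=1$ and $\capa(a,s)\leq Cm^{(d-2)\chi}$. If $d=2$, we have $s\geq M/\rho$ and $a^2\leq CM^{2\chi}y$, so that $s/a^2\geq c\,e^{\Gamma(M)}/y$. It follows that
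\[
\Gamma(M)\leq\log(e+s/a^2)+\log(Cy).
\]
Hence $\Gamma(M)\capa(a,s)\leq C(1+\log y)$, which gives the result in this case too.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:up}]
We may assume that $\lambda\geq8$. A droplet at time $t$ is called \textit{good} if more than half of its monomers are slow. By mass transport and Lemma \ref{lem:clock}, the typical monomer lies in a droplet which is not good with probability at most $C\Lambda^{-p}$.

Let $y\geq8$, and let $m$ and $a$ be as in Lemma \ref{lem:pairs}. We call $i$ \textit{crowded} if at least $m/8$ other monomers start in $\B(x_i,2a)$. Under $\Pp$ the number of these monomers has a Poisson law, with mean at most $C\rho\,m^{d\chi}\leq C\rho\,m$. We choose $\rho_0$ so that this mean is at most $m/16$ for $\rho\leq\rho_0$. By Chebyshev's inequality, the typical monomer is crowded with probability at most $16/m\leq16/y$.

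Let $i$ be a slow monomer which is not crowded and lies in a good droplet of mass in $(m,2m]$. Then $i$ is the first element of at least $m/2-1-m/8\geq m/4$ of the pairs counted in Lemma \ref{lem:pairs}. The mass of a good droplet is less than twice the number of its slow monomers. By mass transport we obtain
\[
\Pp\big(m(t)\in(m,2m]\text{ and the droplet is good}\big)\leq\frac{32}{y}+C\Lambda\,y^{-\beta_0}(1+\log y).
\]
Summing over $y=2^k\lambda$, $k\geq0$, we arrive at
\[
\Pp(m(t)>\lambda M)\leq C\Lambda^{-p}+C\Lambda\,\lambda^{-\beta_0}\log\lambda .
\]
The choice $\Lambda=\lambda^{\beta_0/(p+1)}$ proves the estimate for any $\kappa<\beta_0p/(p+1)$. If $\alpha\geq0$, then $\beta_0=1-(d-2)\chi\geq2\chi$. Since $p>1$, we can then take $\kappa>\chi$.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{th:growth}}

Since $t\leq T(M(t))$ and $m(\cdot)$ is nondecreasing, Proposition \ref{prop:up} gives
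\begin{equation}\label{eq:uptail}
\Pp(m(t)>\lambda M(t))\leq C\lambda^{-\kappa}.
\end{equation}
We also have
\begin{equation}\label{eq:lowtail}
\Pp(m(t)<M(t)/\lambda)\leq C\lambda^{-b\beta}.
\end{equation}
Indeed, the probability is zero if $M(t)\leq\lambda$. Otherwise $t=T(M(t))$, and we use Proposition \ref{prop:low} and \eqref{eq:Tratio}. These two bounds prove \eqref{eq:main}, with a possibly smaller exponent.

The lower bounds in i) and ii) follow from \eqref{eq:main} with a fixed large $\lambda$, and from \eqref{eq:n}. The upper bound in i) is obtained by integrating \eqref{eq:uptail}, where $\kappa>\chi$. If $\beta>1$, we choose $b$ with $b\beta>1$ and integrate \eqref{eq:lowtail} to obtain the upper bound in ii). The remaining case $\beta=1$, $d\geq3$ is the content of Proposition \ref{prop:number} below. \qed

\section{The number density and the case $\beta<0$}\label{sec:further}

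\subsection{The number density for Stokes--Einstein diffusion}

When $\beta=1$, the bound \eqref{eq:lowtail} controls the number density only up to a logarithm. To remove it we must also use encounters between droplets of different sizes.

\begin{proposition}\label{prop:number}
Let $d\geq3$ and $\beta=1$. Then $n(t)\leq C\rho/(1+\rho t)$ for all $t\geq0$.
\end{proposition}

\begin{lemma}\label{lem:trials}
Let $d\geq3$ and $\beta=1$. There exists $C_1$ such that, for all $h\geq1$ and $t\geq0$, the inequality $n(t)\leq4h^{-d}$ implies $n(t+C_1h^d)\leq2h^{-d}$.
\end{lemma}

\begin{proof}
In this case $D(m)=r(m)^{2-d}$. Suppose that $n(t)\leq4h^{-d}$, and that $n(t+Kh^2)>2h^{-d}$ for some integer $K\geq1$. We shall bound $K$.

At the \textit{grid times} $t+kh^2$, $0\leq k<K$, we start \textit{trials}. A trial started at time $t'$ consists of two droplets centred in the same cell of $h\Z^d$. Its \textit{duration} is $s=h^2\lceil r(m)^{d-2}\rceil$, where $m$ is the smaller of the two masses. It is \textit{successful} if one of the two droplets takes part in a merger during $(t',t'+s]$. It is \textit{open} at a time $t''\in[t',t'+s)$ if neither droplet has merged during $(t',t'']$.

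At each grid time, in each cell, we pair the droplets which are not in an open trial, following the order of their leaders, and start a trial for each pair. This procedure is covariant and adapted. Since $h^2/D(m)\leq s\leq2h^2r(m)^{d-2}$, Lemma \ref{lem:pair} shows that a trial of duration $s$ is successful with conditional probability at least $c\,s\,h^{-d}$.

After the pairing at a grid time $t'$, each cell contains at most one droplet which is not in an open trial. The open trials therefore have density at least $\frac12(n(t')-h^{-d})\geq\frac12h^{-d}$. A trial of duration $s$ is open at no more than $s/h^2$ grid times. Thus the density of all the trials, weighted by their durations, is at least $\frac12Kh^{2-d}$. The successful trials then have density at least $cKh^{2-2d}$.

We charge each successful trial to the first of its two droplets which merges, or to the one with the first leader if they merge at the same time. The trial stays open until that time, so no droplet is charged twice. Each merger destroys two droplets. The mergers in $(t,t'']$ have density $n(t)-n(t'')$, so all the mergers after time $t$ have density at most $n(t)$. We conclude that
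\[
cKh^{2-2d}\leq2n(t)\leq8h^{-d},
\]
that is, $K\leq Ch^{d-2}$. Hence $n(t+Kh^2)\leq2h^{-d}$ for $K=\lfloor Ch^{d-2}\rfloor+1$. Since $n$ is nonincreasing and $h\geq1$, the result holds with $C_1=C+1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:number}]
We have $n(0)\leq\rho$. Applying Lemma \ref{lem:trials} successively with $h^d=2^j/\rho$, $j=0,1,\dots$, we obtain $n(2^{j+1}C_1/\rho)\leq2^{1-j}\rho$ for all $j\geq0$. The result follows by monotonicity.
\end{proof}

\subsection{Proof of Theorem \ref{th:gel}}

The argument is a spatial counterpart of the proofs of gelation for \eqref{eq:smol} which sum over ranges of sizes, see \cite{Je}. Suppose that $\beta<0$ and that a regular solution exists. We choose $w\in(0,1)$ with $w^3>q^\beta$ and set $w_k=\frac12(1-w)w^k$.

All the droplets are finite, so $\sum_ku_k(t)=1>\sum_kw_k$. At every time $t\geq0$ there is therefore some $k$ with $u_k(t)\geq w_k$. By Lemma \ref{lem:flux} with $b=1/2$, the set of such times has measure at most
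\[
C\sum_{k\geq0}T_kw_k^{-3}\leq C\,T(1)\sum_{k\geq0}(1+k)\,q^{k\beta}w_k^{-3}<\infty .
\]
This is a contradiction. \qed

\section{Global well posedness for the CBD model}\label{sec:WP}

In this section we prove Theorem \ref{th:WP}, and we assume that $\alpha>-2/d$. We first show that every set of monomers which could form a droplet is well localized. We then show that those sets which would be formed in a short time interval do not percolate. The dynamics in such an interval splits into finite systems.

For a finite set $A\subset\omega$ with $|A|\geq2$, let $\sigma(A)\in[0,\infty]$ be the first time at which the system $A$ consists of a single droplet. It depends only on the monomers of $A$ and on their marks. For $I\subset[0,\infty)$ we define the family of \textit{candidates}
\[
\E_I:=\{A:\ \sigma(A)\in I\}.
\]
By consistency, a droplet $A$ created by a merger at time $s$, in any finite system, satisfies $\sigma(A)=s$.

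An \textit{$I$-chain} is a finite sequence of sets of $\E_I$ in which consecutive sets intersect. The \textit{$I$-component} of a monomer $i$ consists of $i$ and of all the monomers joined to $i$ by an $I$-chain. The main step is the following.

\begin{proposition}\label{prop:perc}
There exists $\rho_0>0$ such that for each $\rho\leq\rho_0$ there is a deterministic sequence $0=t_0<t_1<\dots$, tending to infinity, with the following property. If $I_0=\{0\}$ and $I_k=(t_{k-1},t_k]$ for $k\geq1$, then with probability one all the $I_k$-components are finite, for every $k\geq0$.
\end{proposition}

\subsection{Large candidates are rare}

\begin{lemma}\label{lem:diam}
If $\sigma(A)\leq t_*$ and $m=|A|$, then
\[
\diam A\leq\frac4\chi\, m^\chi+6(1+\log_2m)\max(1,m^{-\alpha/2})\,\max_{j\in A}\sup_{s\leq t_*}|B_j(s)| .
\]
\end{lemma}

\begin{proof}
We follow a monomer $i$ in the system $A$. The leader of its droplet can change only in a merger which at least doubles $m_i$. Thus $[0,\sigma(A)]$ splits into at most $1+\log_2m$ intervals, on each of which there is a fixed leader $j$.

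On such an interval the increment of $Y_i$ has the form $\sum_kg_k(B_j(s_{k+1})-B_j(s_k))$. The coefficients $g_k$ are positive, monotone in $k$, and bounded by $G=\max(1,m^{-\alpha/2})$. Summation by parts bounds this increment by $3G\sup_{s\leq t_*}|B_j(s)|$.

Together with \eqref{eq:dec} and Lemma \ref{lem:jump}, this shows that the distance from $x_i$ to the centre of $A$ at time $\sigma(A)$ is at most half of the stated bound.
\end{proof}

Let $\mathcal L(R,t_*)$ be the event that some set of $\E_{[0,t_*]}$ meets $\B(0,100R)$ and has diameter larger than $R$.

\begin{lemma}\label{lem:long}
There exists $\rho_1=\rho_1(d,\chi)>0$ such that, for every $t_*>0$,
\[
\lim_{R\to\infty}\ \sup_{\rho\leq\rho_1}\PP(\mathcal L(R,t_*))=0 .
\]
\end{lemma}

\begin{proof}
Let $\eta=(\chi/8)^{1/\chi}$, and define $\rho_1$ by $\rho_1|\B(0,102)|=\eta/2$. We set $\gamma=\max(0,-\alpha d/2)<1$ and $\varepsilon=(1-\gamma)/2$.

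Fix $R'=2^kR$ with $k\geq0$ and $R\geq1$. A set which meets $\B(0,100R)$ and has diameter in $(R',2R']$ is contained in $\B(0,102R')$. Consider the event that this ball contains at most $\eta R'^d$ monomers, and that all of them satisfy $\sup_{s\leq t_*}|B_j(s)|\leq R'^{\varepsilon}$. By Chebyshev's inequality and the reflection principle, this event fails with probability at most
\begin{equation}\label{eq:fail}
CR'^{-d}+CR'^d\exp\big(-R'^{2\varepsilon}/(2dt_*)\big),
\end{equation}
uniformly in $\rho\leq\rho_1$.

When it holds, Lemma \ref{lem:diam} and $d\chi\leq1$ show that every set of $\E_{[0,t_*]}$ contained in the ball has diameter at most
\[
\tfrac12R'+C(1+\log R')R'^{\gamma+\varepsilon}.
\]
This is at most $R'$ if $R$ is large, because $\gamma+\varepsilon<1$. Hence $\PP(\mathcal L(R,t_*))$ is bounded by the sum of \eqref{eq:fail} over $k\geq0$, which tends to zero as $R\to\infty$.
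\end{proof}

\subsection{The candidates of a short time interval do not percolate}

Let $\mathcal C_I(x,R)$ be the event that there is an $I$-chain, contained in $\B(x,4R)$, whose first set meets $\B(x,R)$ and whose last set meets the complement of $\B(x,2R)$. This event depends only on the marked monomers in $\B(x,4R)$. Its probability $\pi_I(R)$ does not depend on $x$. The next lemma adapts the argument of \cite{Go}.

\begin{lemma}\label{lem:rec}
There exists $\delta=\delta(d)>0$ with the following property. Let $\rho\leq\rho_1$ and $I\subset[0,t_*]$. Suppose that $R_0$ satisfies $\PP(\mathcal L(R,t_*))\leq\delta/2$ for all $R\geq R_0$, and that $\pi_I(R_0)\leq\delta$. Then all the $I$-components are finite with probability one.
\end{lemma}

\begin{proof}
We cover each of the shells $\{24R\leq|y|\leq25R\}$ and $\{35R\leq|y|\leq36R\}$ by $K=K(d)$ balls of radius $R$, centred in that shell.

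Suppose that $\mathcal C_I(0,20R)$ occurs and $\mathcal L(R,t_*)$ does not. There is then an $I$-chain of sets of diameter at most $R$ which goes from $\B(0,20R)$ to the complement of $\B(0,40R)$. It meets both shells, and hence a covering ball $\B(x,R)$ of each. We follow the chain from a set which meets $\B(x,R)$ up to the first set which meets the complement of $\B(x,2R)$. This part of the chain stays in $\B(x,3R)$, so $\mathcal C_I(x,R)$ occurs.

Centres belonging to different shells are at distance at least $10R$, so the corresponding events are independent. Therefore
\[
\pi_I(20R)\leq K^2\pi_I(R)^2+\PP(\mathcal L(R,t_*)).
\]
We take $\delta=1/(2K^2)$ and $R_n=20^nR_0$. By induction $\pi_I(R_n)\leq\delta$, and then
\[
\pi_I(R_{n+1})\leq\tfrac12\pi_I(R_n)+\PP(\mathcal L(R_n,t_*)).
\]
Lemma \ref{lem:long} now gives $\pi_I(R_n)\to0$.

An infinite component is unbounded. If there is one, then $\mathcal C_I(0,R_n)\cup\mathcal L(R_n,t_*)$ occurs for all large $n$. This has probability zero.
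\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:perc}]
By Lemma \ref{lem:long}, for every $t_*$ there is a radius $R_0(t_*)$ satisfying the first hypothesis of Lemma \ref{lem:rec} for all $\rho\leq\rho_1$. We have $\pi_{\{0\}}(R)\leq\rho|\B(0,4R)|$. We choose $\rho_0\leq\rho_1$ so that $\rho_0|\B(0,4R_0(1))|\leq\delta$. This settles the case of $I_0$.

Now fix $\rho\leq\rho_0$ and $t_*>0$. For a Borel set $I\subset(0,t_*]$, let $\nu(I)$ be the expected number of sets $A\in\E_I$ contained in $\B(0,4R_0(t_*))$. Then $\pi_I(R_0(t_*))\leq\nu(I)$. The measure $\nu$ is finite, because a Poisson variable $N$ satisfies $\EE[2^N]<\infty$.

We claim that $\nu$ has no atoms. Fix $t>0$ and a finite system. Let $0=s_0<s_1<\dots$ consist of time zero and the positive times at which mergers occur. On $\{s_n<t\}$, conditionally on $\F_{s_n}$, the droplets move until $s_{n+1}$ as independent nondegenerate Brownian motions. The equality $s_{n+1}=t$ would require two of these motions to be at time $t$ at a distance exactly equal to the sum of the radii. This has probability zero, which proves the claim.

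We can therefore divide $(0,t_*]$ into finitely many intervals of $\nu$-measure at most $\delta$, and Lemma \ref{lem:rec} applies to each of them. We do this for $t_*=1,2,\dots$, each time keeping the division of $(t_*-1,t_*]$. Shrinking an interval can only shrink its components, so the result follows.
\end{proof}

\subsection{End of the proof of Theorem \ref{th:WP}}

We fix a marked configuration for which the conclusion of Proposition \ref{prop:perc} holds. We claim that, for every $k\geq0$ and every monomer $i$, there are finite sets $A_k(i)\subset S_k(i)$ with the following property:
\begin{equation}\label{eq:stab}
\text{for every finite }S\supset S_k(i),\text{ the block of }\Pa^S_{t_k}\text{ containing }i\text{ is }A_k(i).
\end{equation}
We argue by induction on $k$. We start from $A_{-1}(i)=S_{-1}(i)=\{i\}$, which describe the droplets before the mergers at time zero. Let $V$ be the $I_k$-component of $i$, and set
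\[
U=\bigcup_{j\in V}A_{k-1}(j),\qquad S_k(i)=\bigcup_{j\in V}S_{k-1}(j).
\]
These sets are finite, and $V\subset U\subset S_k(i)$.

Let $S\supset S_k(i)$ be finite. Before the mergers of the interval $I_k$, the set $U$ is a union of droplets of the system $S$, and each of these droplets meets $V$. Suppose that some merger during $I_k$ joins $U$ to its complement, and consider the first one. It involves a droplet contained in $U$, and this droplet meets $V$. The new droplet then belongs to $\E_{I_k}$ and meets $V$, so it is contained in $V\subset U$. This is a contradiction.

Hence $U$ is still a union of droplets at time $t_k$. By consistency, \eqref{eq:stab} holds with $A_k(i)$ equal to the block of $\Pa^U_{t_k}$ containing $i$. The claim is proved.

By consistency again, the history of $A_k(i)$ up to time $t_k$ is the same in all the systems $S\supset S_k(i)$. For every $t$, the partitions $\Pa^S_t$ therefore stabilize locally as $S$ increases to $\omega$. They define a partition $\Pa_t$ of $\omega$ into finite sets.

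Let $S'$ be a finite union of blocks of $\Pa_t$. For all large $S$, the set $S'$ is a union of blocks of $\Pa^S_t$, and $\Pa^S_s$ agrees with $\Pa_s$ on $S'$ for all $s\leq t$. By consistency, both agree there with $\Pa^{S'}_s$. Thus $(\Pa_t)$ is a solution.

To prove uniqueness, let $(\Pa'_t)$ be any solution. Given $i$ and $k$, let $S$ be the union of the blocks of $\Pa'_{t_k}$ which meet $S_k(i)$. By Definition \ref{def:sol}, the droplet of $i$ in $\Pa'$ agrees up to time $t_k$ with its droplet in the system $S$. By \eqref{eq:stab}, it agrees with its droplet in $\Pa$.

Finally, $\Pa_t$ is the local limit of $\Pa^{S}_t$ along $S=\omega\cap\B(0,n)$, so it is measurable and adapted. It commutes with translations by uniqueness. Therefore the solution is regular. \qed

\appendix

\section{Technical results}

For completeness we prove the classical hitting estimates used in Section \ref{sec:growth}.

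\begin{lemma}\label{lem:hit}
Let $a,s>0$.
\begin{itemize}
\item[i)] We have $\int_{|z|>2a}H(z,a,s)\,dz\leq C\,s\capa(a,s)$, where $C=C(d)$.
\item[ii)] If $K\geq1$ and $\max(a,|z|)\leq K\sqrt s$, then $H(z,a,s)\geq c\,s^{1-d/2}\capa(a,s)$, where $c=c(d,K)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $G(z,s)=\int_0^s\PP(|z+W(u)|\leq a)\,du$. The strong Markov property gives
\begin{equation}\label{eq:occ}
H(z,a,s)\inf_{|y|\leq a}G(y,s)\leq G(z,2s),\qquad G(z,s)\leq H(z,a,s)\sup_{|y|\leq a}G(y,s).
\end{equation}
For $|y|\leq a$ we have $\PP(|y+W(u)|\leq a)\asymp\min(1,a^du^{-d/2})$. Integrating in $u$ we find
\begin{equation}\label{eq:G}
G(y,s)\asymp a^d/\capa(a,s)\qquad\text{for }|y|\leq a\leq K\sqrt s ,
\end{equation}
with constants depending on $d$ and $K$.

Since $\int G(z,2s)\,dz=2s|\B(0,a)|$, the first inequality in \eqref{eq:occ} and \eqref{eq:G} prove i) for $s\geq a^2$. If $s<a^2$ and $|z|>2a$, then
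\[
H(z,a,s)\leq\PP\Big(\sup_{u\leq s}|W(u)|\geq|z|/2\Big)\leq Cs^d|z|^{-2d}.
\]
The integral in i) is then at most $Cs^da^{-d}\leq Cs\,a^{d-2}$. In this range $\capa(a,s)\asymp a^{d-2}$ in every dimension $d\geq2$, and i) follows.

Under the assumptions of ii), the density of $z+W(u)$ is at least $cs^{-d/2}$ on $\B(0,a)$ for $s/2\leq u\leq s$. Hence $G(z,s)\geq c\,a^ds^{1-d/2}$. The second inequality in \eqref{eq:occ} and \eqref{eq:G} give ii).
\end{proof}

\end{document}
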